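# A proof of Chicone's conjecture on the critical periods of quadratic centers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every non-isochronous reversible quadratic center has at most two critical periodic orbits. The bound is sharp. With the known results for the other quadratic centers, this proves Chicone's conjecture.

## 1. Introduction

A periodic orbit around a center is *critical* if it is an isolated critical point of the period function. Chicone [1] conjectured that reversible quadratic centers have at most two critical orbits, and that all other quadratic centers have a monotone period.

The second part is known. It is due to Coppel–Gavrilov [3] for Hamiltonian centers, Zhao [14] for codimension four centers, and Long–Liu–Wang [7] and Liu–Long [6] for Lotka–Volterra centers. By [4], the first part reduces to Loud's family

$$\dot x=-y+xy,\qquad \dot y=x+Dx^2+Fy^2. \tag{1}$$

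This case has remained open (see [6]). Apart from results on special subfamilies, the following was known.

- At most two critical orbits bifurcate from the center, and two do occur (Chicone–Jacobs [2]).
- The period is increasing outside the rectangle $(-7,2)\times(0,4)$ (Mañosas–Villadelprat [8]).
- Bifurcations from the outer boundary were studied in [9]. Rojas [11] proved that the criticality there is one for $F=2$, $D\in(-2,0)\setminus\{-1/2\}$. Marín–Villadelprat [10] proved that it is at most two off the segments $\{-1\}\times[0,1]$ and $\{0\}\times[0,2]$.

The local results do not control critical orbits born inside the period annulus. To our knowledge, no explicit bound for the whole family was known.

**Theorem.** *For every $(D,F)\in\mathbb R^2$, the center of (1) at the origin is isochronous or has at most two critical periodic orbits in its whole period annulus.*

**Corollary.** *Chicone's conjecture holds. In particular, the criticality of (1) at the outer boundary is at most two for all parameters.*

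The orbits are in general transcendental, so Picard–Fuchs equations are not available. We use instead that the Mellin transform of the period is a Legendre function. Its integral representations express the derivative of the period through convolutions of positive kernels with densities whose signs can be read off from level curves in the complex plane.

## 2. Notation and tools

Put $m=2F-1$, $\xi=2D+1$, $\alpha=m+1$, $\varepsilon=m-1$. With $z=1-x$ the system is

$$\dot z=zy,\qquad \dot y=Fy^2+p(z),\qquad p=(z-1)(Dz-D-1).$$

The second root of $p$ is $z_s=1+1/D$. From now on the letter $x$ is free, and auxiliary letters are local to each section. For $m\neq0,\pm1$, the orbit through $(1,\sqrt E)$ is

$$y^2=q(z)+(E-q(1))z^\alpha,\qquad q=\frac{1-\xi}{m-1}z^2+\frac{2\xi}{m}z-\frac{1+\xi}{m+1}.$$

Here $zq'-\alpha q=2p$ and $q(1)=2(m-\xi)/(m(m^2-1))$. The period $T=\oint dz/(zy)$ is analytic in $(E,\xi,m)$.

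The case $m\le-1$ is covered by [8]. For $m>-1$ the plan is as follows.

| Parameters | Section |
|---|---|
| $\xi\ge1$; or $\xi\le-m$ with $m\ge0$; or $\xi\le-1$ with $m<1$; or $m\ge6$ | 3 |
| the rest of $-1<\xi<1$, $-1<m<1$, $m\ne0$ | 4 |
| $-1<\xi<1$, $1<m<2$; or $-m<\xi<-1$, $m\le5/4$ | 5 |
| $-1<\xi<1$, $2<m<6$; or $-m<\xi<-1$, $5/4<m<6$ | 6 |
| remaining lines, and the point $(\xi,m)=(-1,1)$ | 7 |

### Counting zeros

Call an analytic function $W$ *tame with gauge* $\phi>0$ if $W/\phi$ is monotone on each of two complementary subintervals of its domain. A tame function vanishes identically or has at most two zeros. Monotonicity is always meant in the weak sense.

**(Z1)** Let $L=\partial^2+a\partial+b$, with piecewise continuous coefficients. If $\phi>0$ is $C^1$, $L\phi=0$ and $LW\ge0$, then $W$ is tame. Indeed, $(W/\phi)'$ times a positive weight is increasing.

**(Z2)** The kernels $k(x)=e^{ax}(1+e^{bx})^{-c}$, with $b,c>0$, are totally positive. Convolution with them does not increase the number of sign changes [5]. Suppose $g$ has at most two sign changes, one of them at $x_0$. Adding multiples of $\delta_{x_0}$ to $g$ shows that $k*g$ is tame with gauge $k(x-x_0)$. If $g$ has sign pattern $(-,+)$, the quotient is increasing. Parts of a sign pattern may be empty.

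**(Z3)** Let $B\ge0$ be integrable and decreasing on $(0,\infty)$, and zero elsewhere. Let $H\le0$ on $(-\infty,x_0)$, and let $H$ be nonnegative and increasing on $(x_0,\ell)$. Then $B*H$ has pattern $(-,+)$ on $(-\infty,\ell)$. Indeed, on $(x_0,\ell)$ its derivative is $\int(H(x)-H(x-y))(-dB(y))\ge0$. This is in the spirit of Yamazato [13].

We also use Wintner's theorem that a convolution of even unimodal measures is even and unimodal.

### Transforms

Write $\hat f(s)=\int e^{-sx}f(x)\,dx$, also for distributions. The sign $\propto$ means equality up to a positive constant. The sign $\doteq$ also allows a factor $e^{cs}$. A transform is *positive* if it comes from a positive measure.

**(P1)** If $a\le b$, then $(s+b)/(s+a)$ and $1/(s+a)$ are positive on $\operatorname{Re}s>-a$. Hence a quotient of canonical products with poles $-a_k$ and zeros $-b_k$, where $a_k\le b_k\le\infty$, is positive. The same holds with $s$ replaced by $-s$.

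**(P2)** Put $\varphi(\lambda)=1/(e^{x/\lambda}-1)$, which is strictly convex in $\lambda$. By Malmstén's formula,

$$s^{-j}\frac{\prod\Gamma(1+a_is)}{\prod\Gamma(1+b_is)}\doteq\exp\int_0^\infty e^{-sx}\kappa(x)\frac{dx}x,\qquad \kappa=j+\sum\varphi(a_i)-\sum\varphi(b_i),$$

whenever $\kappa(0+)=0$. This is positive if $\kappa\ge0$. If $\kappa>0$, the measure has a strictly positive density on $x>0$.

For $0<\beta<1$ and $\lambda>0$ we use the even kernels

$$K_\beta=\frac{\sin\pi\beta}{2\pi(\cosh x+\cos\pi\beta)},\quad \hat K_\beta=\frac{\sin\pi\beta s}{\sin\pi s};\qquad P_\lambda=\frac1{4\lambda\cosh^2(x/2\lambda)},\quad \hat P_\lambda=\frac{\pi\lambda s}{\sin\pi\lambda s}.$$

Put $K_{-\beta}=-K_\beta$ and $K_0=0$. For $0<n<1$, with $\gamma_n=n^n(1-n)^{1-n}$, define

$$\hat B_n(s)=\frac{\gamma_n^s\,\Gamma(1+s)}{\Gamma(1+ns)\Gamma(1+(1-n)s)},\qquad \hat S_n(s)=\frac{\hat K_n(s)}{\hat B_n(s)}=n\hat P_{1-n}(s)\hat B_n(-s). \tag{2}$$

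The residue of $\hat B_n$ at $-j$ is a positive multiple of $\sin^2\pi nj$, and $\hat B_n=O(|s|^{-1/2})$ away from its poles. Therefore

$$B_n(x)=\mathbf 1_{x>0}\sum_{j\ge1}b_je^{-jx},\qquad b_j\ge0.$$

**Lemma 1.** *We have $S_n>0$ and $|S_n'/S_n|=O(1/(1-n))$. If $n\le1/2$, then $S_n'/S_n\le1$. If $n>1/2$, put*

$$\beta=2n-1,\qquad e^{x_*}=\frac{(1+n)^n(2-n)^{1-n}}{2\beta}\ \ge\ \max\Big(1,\frac3{4\beta}\Big).$$

*(a) $S_n'/S_n$ is at least $1$ on $x\le x_*$, and decreases from $1$ on $x\ge x_*$.*

*(b) For $x_*\le u_2<u_1\le\infty$ there are $a,b$, continuous in $(u_1,u_2)$, such that $S_n''+aS_n'+bS_n$ is negative on $(u_2,u_1)$ and positive outside $[u_2,u_1]$.*

*Proof.* Write $\hat S_n$ as a Beta integral and put $e^{-x}=X^{1-n}(1+X)^n/\gamma_n$, $X>0$. This gives $S_n\propto\zeta'$, where $\zeta=1/(X+1-n)$ increases from $0$ to $1/(1-n)$ and

$$\zeta'=c(\zeta)=\zeta+(2n-1)\zeta^2-\nu\zeta^3,\qquad \nu=n(1-n).$$

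Thus $S_n'/S_n=c'(\zeta)$. For $n>1/2$ this equals $1$ at $\zeta_*=2\beta/(3\nu)$, which corresponds to $x_*$. This proves the first assertions and (a). The numerator of $e^{x_*}$ is convex in $n$, has minimum $3/2$, and has value $2$ and slope less than $4$ at $n=1$. This gives the lower bound.

For (b), put $w=\zeta-\zeta_*/2$. Then $c'$ is affine in $w^2$, and $S_n''/S_n=(cc')'$ equals $15\nu^2(w^4-dw)$ plus an affine function of $w^2$, with $d=2c(\zeta_*/2)/(5\nu)>0$. Choose $a,b$ to produce zeros at the points $w_i$ corresponding to $u_i$. The resulting quartic is

$$(w-w_1)(w-w_2)\Big[(w+w_1)(w+w_2)+\frac d{w_1+w_2}\Big].$$

The bracket is positive because $w_i\ge\zeta_*/2>-w$. ∎

Finally, suppose $x$ is strictly monotone along an oriented path. The *density* of a real form $\omega$ on the path is the function $\Phi$ with $\omega=\Phi(x)|dx|$, extended by zero. Our paths lie in the upper half-plane and are level curves of the argument of a product of powers of linear factors. The logarithm of such a product is a Schwarz–Christoffel map, which determines their endpoints.

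## 3. The outer regions

### 3.1. Schaaf's criterion

With $U=-z^{-F}/F$, the system becomes $\ddot U+f(U)=0$, where $f=-z^{-F}p$ and

$$f'=v(z):=Fp-zp'=v_2z^2+v_1z+v_0,\qquad v_2=D(F-2),\quad v_1=-\xi(F-1).$$

Schaaf's criterion [12] gives $dT/dE>0$ if two conditions hold on the projection of the annulus: $5f''^2-3f'f'''>0$ where $f'>0$, and $ff''<0$ where $f'=0$. With $\sigma=zv'/v$ and $\tau=-v_2z^2/v$, the first condition reads

$$5\sigma^2-\tfrac32(m+3)\sigma+6\tau>0. \tag{3}$$

*Let $\xi\ge1$ and $m\ge1$*, excluding the isochrone $(1,1)$. If $v_2\le0$, then $\sigma<0\le\tau$. If $v_2>0$, then $v(1)>0>v(z_s)$, so $v$ has real roots and $-\tau\le\sigma^2/4$. Also $\sigma<0$ where $z<z_s$ and $v>0$. In both cases (3) holds. Any zero of $v$ in the annulus has $z>1$ and $v'<0$, so the second condition holds too.

*Let $m\ge6$ and $-m<\xi<1$.* Now $v$ is concave with $v(1)=1$, which gives the second condition. On the annulus $q>0$. Expressed through the coefficients of $v$, this says

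$$(14m+6)\tau>(m-3)\big[(3m+1)\sigma+m(m-1)\big].$$

So the left side of (3) exceeds $5\sigma^2-A\sigma+C$, where

$$A=\frac{3(m^2+40m+15)}{2(7m+3)},\qquad C=\frac{3m(m-1)(m-3)}{7m+3}.$$

At $m=6$ we have $A=9.7$ and $C=6$, so $A^2<20C$. This persists for $m>6$, because $A/m$ decreases and $C/m^2$ increases.

### 3.2. Two lines

On the following lines, $y^2$ is a trinomial or $q$ is a square, so the transform of $T$ is a product of Beta integrals. Take $x>0$ proportional to $|\log(1-E/q(1))|$, and let $f=(T\mathbf 1_{x>0})'$.

On $\xi=-m$,

$$\hat f\doteq\frac{\Gamma(1+\alpha s)\Gamma(1+(2-\alpha)s)}{\Gamma(1+s)^2}\quad(0<|m|<1),\qquad \hat f\doteq\frac{\Gamma(1+s)^2\Gamma(1+\varepsilon s)}{s\,\Gamma(1+\alpha s)}\quad(m>1).$$

By (P2), $dT/dx>0$. In the second case we use $\varphi'<1/x<\varphi(1)+\frac12$.

On $\xi=1$, put $n=-m$ if $-1<m<0$, and $n=m/\alpha$ if $0<m<1$. Then

$$\hat f\doteq\frac{\Gamma(1+(1-n)s)\Gamma(1+2ns)}{\Gamma(1+s)\Gamma(1+ns)}.$$

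For $n>1/2$, (P2) gives $dT/dx>0$. For $n\le1/2$, it shows that $1/\hat f(-s)$ is the transform of a positive measure $\nu$ on $x\le0$. The reflection formula gives

$$\hat f(s)\hat f(-s)\propto2-\hat J(s),\qquad \hat J=\frac{\sin\pi(1-2n)s}{\sin\pi(1-n)s\,\cos\pi ns},$$

and $J\ge0$ is even and unimodal. Hence $f\propto-J*\nu$ on $x>0$, which is increasing. So $T$ is convex in $x$.

### 3.3. A hyperbolic equation

Put $\mu=2m(m^2-1)$ and $E=4(m-\xi)(1-e^{-\mu t})/\mu$, with the obvious limit when $\mu=0$. Then $T(t,\xi)$ satisfies

$$T_{t\xi}+RT_{\xi\xi}+R_1T_\xi+kT=0, \tag{4}$$

$$R=(\xi^2-m^2)(\xi^2-1),\qquad R_1=R'-\xi^2+m^2,\qquad k=\tfrac14(5\xi^2-4\xi-m^2).$$

To see this, consider $T=\oint z^{-1}(az^2+bz+c+hz^\alpha)^{-1/2}dz$, and put $\theta=h\partial_h$, $\mathsf b=b\partial_b$. The identity $T_{bb}=T_{ac}$ and the two scaling symmetries give

$$4ac\,\mathsf b(\mathsf b-1)T=b^2(\mathsf b+\alpha\theta)(\mathsf b+1+(2-\alpha)\theta)T.$$

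On our family,

$$\frac{b^2}{4ac}=\frac{\xi^2(m^2-1)}{m^2(\xi^2-1)},\qquad \theta=-\frac{\partial_t}\mu,\qquad \mathsf b=-\xi\Big[(\xi^2-1)\partial_\xi+\frac{\partial_t}{2m(\xi-m)}+\frac{\xi-1}2\Big].$$

Substitution gives (4), which extends to $\mu=0$ by continuity. Since $T=2\pi$ on $t=0$ and on $\xi=m$, at $t=0$ we have

$$T_t=-2\pi\int_m^\xi k,\qquad T_{tt\xi}=2\pi\Big[Rk'+k\Big(R_1+\int_m^\xi k\Big)\Big]. \tag{5}$$

**Lemma 2.** *Consider the quadrant $\sigma t\ge0$, $\sigma(\xi_0-\xi)\ge0$ in one of these cases:*

- *$\sigma=1$, $\xi_0=-|m|$;*
- *$\sigma=1$, $\xi_0=-1$, $1<m\le5/4$;*
- *$\sigma=-1$, $\xi_0=1$, $|m|<1$.*

*Let $u$ be $\sigma T_t$ or $T_{tt}$. Suppose $u\ge0$ on $\xi=\xi_0$, and $-\sigma u_\xi>0$ on $t=0$ for $\xi\neq\xi_0$. Then $u>0$ for $\xi\ne\xi_0$, as long as the periodic orbit exists.*

*Proof.* In each case $k>0$ for $\xi\ne\xi_0$. The orbit exists for all $|t|$, unless the annulus is bounded by a saddle loop. Then it exists for $|t|<\int_{|\xi|}^\infty d\xi'/R(\xi')$, and this boundary is a characteristic $d\xi/dt=R$. So the domain is stable under moving along characteristics towards $t=0$, and under moving towards $\xi_0$.

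The function $w=-\sigma u_\xi$ satisfies

$$\sigma(w_t+Rw_\xi+R_1w)=ku,\qquad u=u(t,\xi_0)+\sigma\int_\xi^{\xi_0}w .$$

Integration along characteristics gives a Volterra equation with nonnegative kernel and positive data. Hence $w>0$ and $u>0$. ∎

The first case, with $u=T_t$ and §3.2, gives $T_t>0$ for $\xi<-|m|$. This covers the whole annulus unless $m<0$ and $\xi>-1$.

For $\xi\ge1$ and $-1<m<-1/2$, the third case gives $-T_t>0$. For $\xi\ge1$ and $-1/2\le m<1$, use $u=T_{tt}$. The function $R_1+\int_m^\xi k$ increases on $\xi\ge1$ from the value $1-m^2-(1-m)^2(2m+1)/12>0$. So (5) and §3.2 verify the hypotheses. Thus $T$ is convex in $t$, and there is at most one critical orbit.

## 4. The square $|\xi|<1$, $0<|m|<1$

Put $n=|m|$. After rescaling, the period is

$$T_\eta(h)=\int\frac{dz}{z\sqrt{hz^\alpha-Q_\eta}},\qquad Q_\eta=1+2\eta z+z^2,\qquad \eta=-\frac\xi m\sqrt{\frac{1-m^2}{1-\xi^2}} .$$

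The integral is between the two positive roots, and $h>h_\eta:=\min_{z>0}Q_\eta z^{-\alpha}$. Extend $T_\eta$ by zero, so that $dT_\eta$ has an atom at $h_\eta$.

### 4.1. Two representations

**Lemma 3.** *For $h>h_\eta$,*

$$T_\eta'(h)=-\frac{\sin\pi m}\pi\int\frac{v\,dT_{-\eta}(v)}{v^2+2vh\cos\pi m+h^2}. \tag{6}$$

*Proof.* Let $h\ne0$. On each side of the negative axis, the imaginary part of $Q_\eta-hz^\alpha$ has a fixed sign. By the argument principle, its only zeros in the slit plane are the two positive ones. Cauchy's theorem in the upper half-plane gives

$$T_\eta(h)=\pi+\int_0^\infty\operatorname{Im}\big(Q_{-\eta}(r)+he^{i\pi m}r^\alpha\big)^{-1/2}\frac{dr}r .$$

Differentiate, insert $(V+\zeta)^{-3/2}=\frac2\pi\int_V^\infty(v-V)^{-1/2}(v+\zeta)^{-2}dv$, and integrate by parts in $v$. The case $h=0$ follows by continuity. ∎

For $\eta>-1$, let $\mathcal V(t)=(1-t^2)^n(t+\eta)^{1-n}$. Let $t_c$ be its maximum point on $(\max(-1,-\eta),1)$, and put $x=\log|\mathcal V/\mathcal V(t_c)|$. On the curve $\arg\mathcal V=0$ from $t_c$ to $\infty$, let $\Phi_\eta$ be the density of

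$$d\arg(t+\eta)\quad(m>0),\qquad d\arg\frac{1+t}{1-t}\quad(m<0).$$

This definition and the next lemma also apply when $m>1$ and $\eta>1$.

**Lemma 4.** *For small $s>0$,*

$$\frac{\Gamma(s+\frac12)}{\Gamma(s)}\int_0^\infty z^{\alpha s-1}Q_\eta^{-s-1/2}dz\doteq\frac{\Gamma(1+ns)\Gamma(1+(1-n)s)}{\Gamma(1+s)}\hat\Phi_\eta(s).$$

*Moreover $\Phi_\eta>0$ on $x>0$, except possibly when $m>0>\eta$.*

*Proof.* Put $x_0=(1-\eta)/2$. Expansion in $x_0$ shows that the integral equals

$$\frac{\Gamma(\alpha s)\Gamma(1+(2-\alpha)s)}{\Gamma(1+2s)}\,{}_2F_1(\alpha s,1+(2-\alpha)s;1+s;x_0).$$

Likewise, on a vertical line between $\max(0,x_0)$ and $1$,

$$\frac1{2\pi i}\int\frac{du}{(u(1-u))^a(u-x_0)^c}=\frac{\Gamma(2a+c-1)}{\Gamma(a)\Gamma(a+c)}\,{}_2F_1(c,2a+c-1;a+c;x_0).$$

Take $a=ns$ if $m>0$ and $a=ns+1$ if $m<0$, with $a+c=1+s$. Put $t=2u-1$ and deform the contour. This proves the identity.

For $m>0$, we have $\Phi_\eta=\operatorname{Im}[\mathcal V/((t+\eta)\mathcal V')]$, which has the sign of

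$$\frac{1+\eta}{|t-1|^2}-\frac{1-\eta}{|t+1|^2}.$$

For $m<0$, the corresponding expression is $\operatorname{Im}[2\mathcal V/((1-t^2)\mathcal V')]$. It is negative inside, and positive outside, the possibly empty disc

$$|t+\eta|^2<\frac{1-n}{1+n}(\eta^2-1). \tag{7}$$

When $n<1$, the curve lies in $\operatorname{Re}t>0$, since $\arg\mathcal V>0$ elsewhere. The sign assertions follow. ∎

For $\eta>-1$ put $x=\log(h/h_\eta)$. Let $f_\eta$ be $dT_\eta$ in this variable, and let $W=dT_\eta/dx$ on $x>0$. Integrating first in $h$ shows that $\hat f_\eta$ is $\doteq$ the left side in Lemma 4. The supports of $f_\eta$, $B_n$ and $\Phi_\eta$ all start at $0$, so

$$\hat f_\eta\propto\hat\Phi_\eta/\hat B_n. \tag{8}$$

Let $\eta<1$. By (6) and (8), $-m|h|T_\eta'(h)$ is a positive multiple of a translate of $S_n*\Phi_{-\eta}$ for $h>0$, and of $S_{1-n}*\Phi_{-\eta}$ for $h<0$. At $h=0$, the integral in (6) is a positive multiple of $\hat f_{-\eta}(1)$. So there are no critical orbits if $m<0$, $\eta<1$, or if $m>0$, $\eta\le0$.

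Section 3 covers $\eta=1$, and also $m>0$, $\eta>1$. Two cases remain.

### 4.2. The case $m>0$, $0<\eta<1$

We claim that $\Phi=\Phi_{-\eta}$ is positive and decreasing up to some point, and negative afterwards.

On its curve write $t-\eta=\sqrt{1-\eta^2}\,re^{i\vartheta}$. Put $u=\log r$, $\kappa=(1-n)/n$ and $b=2\eta/\sqrt{1-\eta^2}$. Then $0<(\kappa+1)\vartheta<\pi$, and

$$b=\frac Ar-Cr,\qquad A=\frac{\sin\kappa\vartheta}{\sin(\kappa+1)\vartheta},\quad C=2\cos\vartheta-A,$$

$$\frac xn=\kappa u+\log(1+e^{2u})+\log\frac{\sin\vartheta}{\sin(\kappa+1)\vartheta}+\text{const}. \tag{9}$$

Both quotients of sines are increasing and log-convex. Also $AC=1-\sin^2\vartheta/\sin^2(\kappa+1)\vartheta$ is strictly decreasing.

Put $\Delta=A/r+Cr$. Then $\Delta^2=b^2+4AC$, so $\Delta$ vanishes at most once. Moreover $\Delta\,du=(A'/r-C'r)\,d\vartheta$, with a positive bracket. So $\vartheta$ increases while $\Delta>0$ and decreases afterwards.

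On the first part,

$$\Delta(Cu'+C')=(AC)'/r\le0,\qquad \Delta(Au'-A')=-r(AC)'\ge0,$$

$$\Delta u''=r^{-1}(Au'^2-2A'u'+A'')-r(Cu'^2+2C'u'+C'').$$

The first bracket is nonnegative by log-convexity. The second is at most $C'u'+C''\le-2(u'\sin\vartheta+\cos\vartheta)$. This is nonpositive, because $u'\ge A'/A\ge-\cot\vartheta$. So $u$ is convex in $\vartheta$. By (9), so is $x$, and the claim follows.

By (2), $-W$ is a positive multiple of a translate of $P_{1-n}*g$, where $g(x)=\int_0^\infty B_n(y)\Phi(x+y)\,dy$. For $x\le0$ we have $g>0$, because $B_n$ decreases and the primitive $\vartheta$ of $\Phi$ is positive. By the mirror image of (Z3), $g$ has pattern $(+,-)$. By (Z2), $W$ has at most one zero.

### 4.3. The case $m<0$, $\eta>1$

Now $h_{-\eta}<0$. Put $e^\ell=|h_{-\eta}|/h_\eta$ and $M=K_{1-n}*f_\eta\propto S_{1-n}*\Phi_\eta>0$.

By (6), $|v|T'_{-\eta}(v)$ equals $K_n*f_\eta$ for $v>0$, and $M$ for $v<0$. We have $T_{-\eta}(0)=\pi=(1-n)T_\eta(\infty)=\int M$. So the atom of $dT_{-\eta}$ has mass $\int_\ell^\infty M$. Apply (6) again, and use $\hat K_n^2-\hat K_{1-n}^2=\hat K_{2n-1}$:

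$$W=K_{2n-1}*f_\eta+\int_\ell^\infty\big[K_{1-n}(x-y)-K_{1-n}(x-\ell)\big]M(y)\,dy. \tag{10}$$

**Suppose $n\le1/2$.** Put $\hat J=\sin\pi(1-2n)s/\sin\pi(1-n)s$, so that $J\ge0$. The first term of (10) is $-J*M$. Hence $W<0$ on $x\le\ell$. Next,

$$W=-J*(M\mathbf 1_{<\ell})-K_{1-n}(x-\ell)\int_\ell^\infty M+\mathcal K*(M\mathbf 1_{>\ell}),\qquad \hat{\mathcal K}=\frac{\sin^2\pi ns}{\sin\pi s\,\sin\pi(1-n)s}.$$

On $u\ge0$, both $-K_{1-n}'/K_{1-n}$ and, if $n<1/2$, $-J'/J$ are at least $\tanh u$. For the second, put $\lambda=1/(1-n)$. Then $-J'/J=\lambda\sinh\lambda u/(\cosh\lambda u+\cos\pi\lambda)$. The bound is clear if $\lambda\le3/2$. Otherwise this quantity is at least $\lambda\tanh(\lambda u/2)\ge\frac12\lambda^2\tanh u$.

The kernel $\mathcal K$ is even and unimodal, and it is $1/\cosh$ convolved with an even positive measure. So $-\mathcal K'/\mathcal K\le\max(0,\tanh u)$.

Therefore $\cosh(x-\ell)W$ increases on $x\ge\ell$, and $W$ has at most one zero.

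**Suppose $n>1/2$**, and put $\beta=2n-1$. We use different differential inequalities on two overlapping ranges.

*Small $x$.* Let $n\le2/3$ and $h_1=\sin\frac{\pi(2-3n)}4\big/\sin\frac{\pi(2-n)}4$. We claim that

$$(\partial-1)(\partial-2)W\ge0\qquad\text{for }e^{x-\ell}\le h_1. \tag{11}$$

Apply the operator to (10). The first term gives a transform

$$\doteq\frac{\Gamma(3-s)}{\Gamma(1-\beta s)}\cdot\frac{\Gamma(1+ns)}{\Gamma(1+\beta s)}\,\Gamma(1+(1-n)s)\,\hat\Phi_\eta,$$

which is positive by (P1). The second term is a positive mixture of $-K_{1-n}'(x-y)$, $y\ge\ell$. With $X=e^x$ and $\omega=e^{i\pi(1-n)}$, we have $K_{1-n}\propto\operatorname{Im}\frac\omega{X+\omega}$. Its third $X$-derivative, $-6\operatorname{Im}\frac{\omega}{(X+\omega)^4}$, is nonpositive for $X\le h_1$. This proves (11).

*Large $x$.* Let $G$ be the density of $d\arg\frac{1+t}{1-t}$ on the curve $\arg\mathcal V=(1-n)\pi$, which runs from $-1$ to $\infty$. For small $s<0$, let $\psi$ and $-e^{i\pi ns}\psi_1$ be the integrals of $(\mathcal V/\mathcal V(t_c))^{-s}\,2dt/(1-t^2)$ over $(-1,1)$ and $(1,\infty)$. Both $\psi$ and $\psi_1$ are real. Cauchy's theorem gives

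$$\hat\Phi_\eta=-\psi_1\sin\pi ns,\qquad \hat G=\psi\sin\pi(1-n)s-\psi_1\sin\pi s.$$

Hence $\hat S_n\hat G=\hat\Phi_\eta/\hat B_n+\pi n(1-n)s\hat B_n(-s)\psi$. The last term is supported in $x\le0$. So

$$W\propto S_n*G\qquad\text{on }x>0.$$

The density $G$ is negative exactly where the curve is in the disc (7). Let $R$ be the radius of this disc. Along its upper semicircle, the angular derivative of $\arg\mathcal V$ is

$$1+\frac n2\Big[\frac{R^2-(\eta-1)^2}{|t+1|^2}+\frac{R^2-(\eta+1)^2}{|t-1|^2}\Big].$$

If $R\le\eta-1$, this is strictly increasing. Otherwise $R<(\eta+1)/3$, and it is positive. So the curve meets the circle at most twice.

If $G\ge0$ we are done. Otherwise $G<0$ exactly on an interval $(x_1,x_2)$, with $x_1\ge-\infty$. For $x\ge x_2-x_*$, apply Lemma 1(b) with $u_i=x-x_i$. It gives an operator $L$ with $LW\ge0$ and $LS_n(x-x_2)=0$. If $x_2\le x_*$, then (Z1) finishes the proof. Otherwise we need the following.

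**Lemma 5.** *If $x_2>x_*$, then $n<0.55$ and $e^{x_2-x_*-\ell}<h_1$.*

Given this, (11) holds on $x\le x_2-x_*$. Continue $S_n(x-x_2)$ to that range by a multiple of $e^x$. The result is $C^1$ by Lemma 1(a), and (Z1) shows that $W$ is tame.

*Proof of Lemma 5.* Let $t$ be the point where the curve leaves the disc. Put

$$w=-\bar t/\eta,\quad \delta=\eta^{-2},\quad \vartheta=\arg w,\quad \phi=-\arg(1-w),\quad \Lambda=\arg(w^2-\delta),\quad \rho=|w^2-\delta|/\delta.$$

Then $|1-w|\le r:=\sqrt{(1-n)/(1+n)}$, and the equation of the curve is

$$n\Lambda=\beta\pi+(1-n)\phi. \tag{12}$$

Since $\mathcal V(t_c)\ge\mathcal V(0)$, we have $\rho^n\ge e^{x_2}>\max(1,3/(4\beta))$. Also $2n\vartheta\le2n\tan\vartheta\le\sqrt{2n(1-n)}<0.708$.

The law of sines gives $\sin(\Lambda-2\vartheta)=\rho^{-1}\sin2\vartheta$, so $\Lambda-2\vartheta\le2\vartheta/\rho$. Then (12) yields $\beta\pi+(1-n)\phi\le0.708(1+4\beta/3)$. Hence $n<2/3$ and $\phi\le1.416$.

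The maximum of $2n\vartheta-(1-n)\phi$ on the half-disc $|1-w|\le r$ is $\pi n/2-\arcsin n$, attained where $\sin\phi=\cos2\vartheta=n$. So (12) also gives

$$\tfrac32\pi n-\pi+\arcsin n\le n\arcsin\big((4\beta/3)^{3/2}\big).$$

On $[0.55,2/3]$, the left side exceeds $0.032+4.7(n-0.55)$. The right side is convex, with end values below $0.027$ and $0.21$. Therefore $n<0.55$.

It follows that $\rho>38$, $|w|^2\le1.156$ and $r^{1-n}\le0.76$. Since $\cos2\vartheta\ge1/3$, we get $|w^2-\delta|\le|w|^2$ and $\delta<0.0305$.

The functions $Q_\eta(t)t^{-\alpha}$ and $\mathcal V(t)$ have the same critical points, the roots of $(1+n)t^2+2n\eta t=1-n$. At these points both moduli are fixed multiples of $|t|^n(t+\eta)$. So $e^\ell\mathcal V(t_c)=\max_{(-\eta,-1)}|\mathcal V|\ge|\mathcal V(-2\eta/3)|$. Thus

$$e^{x_2-\ell}\le3r^{1-n}\Big(\frac{1.156}{4/3-3\delta}\Big)^n<2.21<0.298\cdot7.5<h_1e^{x_*}.\qquad∎$$

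## 5. The strip $|\xi|<1$, $1<m<2$

### 5.1. A convolution formula

After rescaling, $T=\int z^{-1}(q-hz^\alpha)^{-1/2}dz$ for $0<h<h_c$, where

$$q=\big(z-\cot\tfrac{\vartheta_0}2\big)\big(z+\tan\tfrac{\vartheta_0}2\big).$$

Here $\cos\vartheta_0$ has the sign of $-\xi$. Put $x=\log(h/h_c)<0$ and $W=dT/dx$.

Let $\mathcal V(t)=C(1-2t\cos\vartheta_0+t^2)^mt^{-\varepsilon}$, normalized by $\min_{t>0}\mathcal V=1$. Put

$$e^\ell=\min_{t<0}|\mathcal V|,\qquad I_\pm(s)=\int_{\pm t>0}|\mathcal V|^{-s}\frac{dt}{|t|}.$$

Then $\ell$ has the sign of $-\xi$. With $x=\log|\mathcal V|$ and $t_0=e^{i\vartheta_0}$, define three densities:

- $\Phi_0$, of $d\arg t$ on $\arg\mathcal V=0$, from the positive critical point to $t_0$;
- $\Phi_2$, of $-d\arg t$ on $\arg\mathcal V=-\pi\varepsilon$, from the negative critical point to $t_0$;
- $\Phi_1$, of $-d\arg t$ on $\arg\mathcal V=\pi$, from $t_0$ to $\infty$.

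For $0<s<1/m$, compare the two determinations of $\mathcal V$ on a cut from $t_0$ to $\infty$. This gives

$$\int_0^{t_0}\mathcal V^{-s}\frac{dt}t=\frac{e^{i\pi ms}I_+-e^{-i\pi s}I_-}{2i\sin\pi ms}.$$

Hence

$$\hat\Phi_0=\frac{I_-\cos\pi s-I_+\cos\pi ms}{2\sin\pi ms},\quad \hat\Phi_2=\frac{I_+\cos\pi s-I_-\cos\pi ms}{2\sin\pi ms},\quad \hat\Phi_1=\frac{I_--I_+\cos\pi\varepsilon s}{2\sin\pi ms}.$$

So $H:=\Phi_2-K_\varepsilon*\Phi_1$ satisfies

$$\hat H=\frac{I_+\cos\pi(1-\varepsilon)s-I_-\cos\pi s}{2\sin\pi s}. \tag{13}$$

Define $\mathcal B$ by $\hat{\mathcal B}(s)=\hat B_{1/m}(ms)$. We claim that

$$W\propto P_\varepsilon*\mathcal B*H\qquad\text{on }x<0. \tag{14}$$

Put $\sigma=-s$ and

$$\mathsf F=\frac{{}_2F_1(\frac12-\sigma,\frac12+\sigma;\frac32+m\sigma;\sin^2\frac{\vartheta_0}2)}{\Gamma(\frac32+m\sigma)}.$$

By Euler's integral and Pfaff's transformation, $T\mathbf 1_{x<0}$ has transform $\doteq\Gamma(\sigma)\Gamma(1+\varepsilon\sigma)\mathsf F$. Moving the path of $\Phi_0$ to the unit circle gives a Mehler–Dirichlet integral:

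$$\hat\Phi_0\doteq\int_0^{\vartheta_0}(\cos\vartheta-\cos\vartheta_0)^{m\sigma}\cos\sigma\vartheta\,d\vartheta\doteq\Gamma(1+m\sigma)\mathsf F.$$

Comparing supports, $(T\mathbf 1_{x<0})'$ has transform $\propto-\hat\Phi_0/\hat{\mathcal B}(-s)$. By the reflection formula, this is $\propto\hat P_\varepsilon\hat{\mathcal B}\hat H-\pi\varepsilon s\hat{\mathcal B}I_+$. The last term is supported in $x\ge0$, which proves (14).

For $X=e^x<e^\ell$, inversion of (13) gives

$$2\pi H=\int_{t<0}\frac X{|\mathcal V|-X}\frac{dt}{|t|}-\operatorname{Re}\int_{t>0}\frac{Xe^{i\pi\varepsilon}}{\mathcal V-Xe^{i\pi\varepsilon}}\frac{dt}t. \tag{15}$$

If also $X<1$, this equals $\sum_{j\ge1}c(j)X^j$, where

$$c(s)=I_-(s)-I_+(s)\cos\pi\varepsilon s.$$

The paths of $\Phi_2$ and $\Phi_1$ form one curve $\Gamma$. Put $w=-\bar t=re^{i\vartheta}$, $\gamma=\varepsilon/m$ and $b=2\cos\vartheta_0$. Along $\Gamma$, the function $\tau=w^{-\gamma}(1+bw+w^2)$ is real and decreases through $0$, with $|\tau|\propto e^{x/m}$. Thus

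$$r^2\sin(2-\gamma)\vartheta+br\sin(1-\gamma)\vartheta=\sin\gamma\vartheta. \tag{16}$$

If $\xi\ge0$, this has at most one positive root $r$. So $\vartheta$ increases and $\Phi_1,\Phi_2\ge0$. By symmetry, $\Phi_0\ge0$ if $\xi<0$.

If $\xi<0$, there are at most two roots, so $\vartheta$ increases and then possibly decreases. In this case (16) gives, at every point of $\Gamma$ after the first,

$$M:=\int\tau\,d\vartheta=\operatorname{Im}\int\tau\frac{dw}w=\frac{r^{-\gamma}}{2-\gamma}\Big[\frac{br\sin(1-\gamma)\vartheta}{1-\gamma}+\frac{2\sin\gamma\vartheta}\gamma\Big]>0.$$

**Lemma 6.** *Let $k\ge0$. Suppose $e^{u/m}k(u)$ decreases on $u>u_0$ and $e^{u/m}(k*K_\varepsilon)(u)$ increases on $\mathbb R$. Then on $x>\ell+u_0$:*

*(a) if $\xi\ge0$, then $e^{x/m}k*H$ decreases;*

*(b) if $\xi<0$, then $k*H>0$. This remains true if $\Gamma$ is stopped at any point after $t_0$.*

*Proof.* Part (a) follows from $\Phi_1,\Phi_2\ge0$. For (b), the two weighted kernels have the same limit at $+\infty$, because $\hat K_\varepsilon(1/m)=1$. Hence $e^{x/m}k*H\propto\int_\Gamma\omega\,dM$, with a weight $\omega\ge0$ that decreases along $\Gamma$. Integrate by parts and use $M>0$. ∎

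Put $k_0=P_\varepsilon*\mathcal B$. By (2), $k_0(u)\propto S_{1/m}(-u/m)$ and $(k_0*K_\varepsilon)(u)\propto S_{\varepsilon/m}(-u/m)$. By Lemma 1, Lemma 6 applies to $k_0$ with $u_0=-mx_*$, where $x_*$ corresponds to $n=1/m$. Comparing logarithmic derivatives by Lemma 1(a), we also get:

**(∗)** If $\tilde H\ge0$ before $\ell$ and $\tilde H\le0$ after $\ell$, then $(k_0*\tilde H)/k_0(x-\ell)$ decreases on $x\le\ell+u_0$.

### 5.2. The cases $\xi\ge0$ or $\varepsilon\ge1/2$

Let $\xi\ge0$. Then $I_-\ge I_+$, so $H\ge0$ before $\ell$. After $\ell$, we have $H=-K_\varepsilon*\Phi_1\le0$. By (∗) and Lemma 6(a), $W$ divided by a positive continuous function is decreasing. So it has at most one zero.

Let $\xi<0$ and $\varepsilon\ge1/2$. By (15), $H>0$ before $\ell$. If $\Phi_1\le0$, then $H\ge0$ everywhere and $W>0$. Otherwise stop $\Gamma$ at the maximum of $\vartheta$, which gives a function $H^+\le H$. Let $\tilde H$ equal $\max(H^+,0)$ before $\ell$ and $H^+$ after $\ell$. Then $H^+\le\tilde H\le H$. By Lemma 6(b) and (∗), $k_0*\tilde H>0$ everywhere. So again $W>0$.

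### 5.3. The case $\xi<0$, $\varepsilon<1/2$

**Lemma 7.** *If $1\le s\le1/(2\varepsilon)$ and $c(s)=0$, then $c'(s)>0$.*

*Proof.* Put $\lambda=\varepsilon s$, $\nu=ms$, $w=\cos^{2\nu}\omega$ and $\omega_0=\pi/2-\vartheta_0$. The function

$$y(\omega)=\int_0^\infty t^{\lambda-1}(1+2t\sin\omega+t^2)^{-\nu}dt$$

satisfies $(wy')'=\varepsilon\alpha s^2wy$, as its expansion in $\sin\omega$ shows. Up to a positive factor, $c(s)$ is $Y(\omega_0)$, where

$$Y=\frac{y(\omega)-y(-\omega)\cos\pi\lambda}{(1-\cos\pi\lambda)y(0)}.$$

With $\mathsf g(a)=\Gamma(a+\frac12)/\Gamma(a)$, we have $Y(0)=1$ and

$$-Y'(0)=\varrho:=2\cot^2(\pi\lambda/2)\,\mathsf g(\lambda/2)\,\mathsf g(\alpha s/2).$$

Suppose $Y(\omega_0)=0$. By the equation, $Y$ decreases on $[0,\omega_0]$. Green's identity for $s\partial_sY$ gives

$$\big(w|Y'|\,s\partial_sY\big)(\omega_0)=-s\varrho_s+\int_0^{\omega_0}\big(2\varepsilon\alpha s^2wY^2-w'YY'\big)\ge-s\varrho_s-\tfrac12\sqrt\nu,$$

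since $|w'|\le\sqrt\nu$ for $\nu\ge1$.

The function $d(a)=a\mathsf g'/\mathsf g=a\int_0^\infty e^{-at}(1+e^{-t/2})^{-1}dt$ decreases from $1$ to $1/2$, and $d(1)=2-2\log2<2/3$. Hence

$$-\frac{s\varrho_s}\varrho=\frac{2\pi\lambda}{\sin\pi\lambda}-d(\lambda/2)-d(\alpha s/2)\ge\frac{1+\pi^2\lambda^2}3\ge\frac{2\pi\lambda}3.$$

The bounds on $d$ also give $\mathsf g(\lambda/2)\ge2\lambda\mathsf g(1/4)>0.67\lambda$ and $\mathsf g(\alpha s/2)\ge\mathsf g(1)\sqrt{5\nu/6}>0.8\sqrt\nu$. Finally, $\lambda\cot(\pi\lambda/2)\ge1/2$. So $-s\varrho_s>0.56\sqrt\nu$, which suffices. ∎

We show that $g=\mathcal B*H$ has pattern $(-,+)$, treating three ranges.

*The range $x<0$.* Put $J=\lfloor1/(2\varepsilon)\rfloor$ and $\delta=\pi\varepsilon$. By Lemma 7, there is an integer $j_0\in[0,J]$ with $(j-j_0)c(j)\ge0$ for $1\le j\le J$. For the terms with $j>J$, note that

$$-\sum_{i\ge1}X^i\cos\delta(J+i)=\frac{X\cos\delta J-\cos\delta(J+1)}{X+X^{-1}-2\cos\delta}$$

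is positive and increasing on $(0,1)$. Apply this with $X/\mathcal V$ in place of $X$ inside $I_+$. It follows that $X^{-j_0}H$ is increasing.

*The range $0<x<\ell$.* Eliminating $I_+$ from (13) gives, for $0<s<1/(2m)$,

$$\hat H=\frac{\cos\pi s\sin\pi\varepsilon s}{\cos\pi ms}I_--\hat e\,\hat\Phi_0,\qquad \hat e=\frac{\cos\pi(1-\varepsilon)s\,\sin\pi ms}{\cos\pi ms\,\sin\pi s}.$$

On $u<0$, the first multiplier has a kernel proportional to

$$\frac1Z-\frac{Z\sin\theta}{Z^2+\cos^2\theta},\qquad Z=\sinh\frac{|u|}{2m},\quad \theta=\frac{\pi(1-\varepsilon)}{2m}.$$

This increases with $u$. Since $I_-$ comes from a positive measure on $x\ge\ell$, the first term increases on $x<\ell$.

By Malmstén's formula, $e/m$ is an even infinitely divisible law with Lévy density

$$\int_{1/(2m)}^{1/2}\frac{da}{4\cosh^2(au/2)}+\int_{1/2}^{1/(2-2\varepsilon)}\frac{\cosh au}{2\sinh^2au}\,da.$$

This decreases in $|u|$. By compound Poisson approximation and Wintner's theorem, $e$ is unimodal. Since $\Phi_0\ge0$ is supported in $x\le0$, the function $e*\Phi_0$ decreases on $x>0$. So $H$ increases on $(0,\ell)$.

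By these two ranges and (Z3), $g$ has pattern $(-,+)$ on $x<\ell$.

*The range $x>\ell$.* The transform

$$(1+ms)\hat{\mathcal B}\hat K_\varepsilon\doteq\frac{\Gamma(2+ms)}{\Gamma(1+\varepsilon s)^2}\cdot\frac{\Gamma(1-s)}{\Gamma(1-\varepsilon s)}$$

is positive by (P1), because $m\ge3\varepsilon$. So Lemma 6(b) applies with $k=\mathcal B$ and $u_0=0$. It gives $g>0$.

By (14) and (Z2), $W$ has pattern $(-,+)$ and at most one zero.

**A consequence.** Let $1<m\le5/4$. By (5), $T_t(0,-1)=\frac\pi6(m+1)(2m^2-11m+11)>0$. Since $x=-\mu t$, we have $W(0)<0$ for $\xi$ slightly greater than $-1$. Hence $W<0$ on all of $x<0$ for such $\xi$. In the limit, $T_t\ge0$ on $\xi=-1$. The second case of Lemma 2 now gives $T_t>0$ for $\xi<-1$.

## 6. The remaining regions with $m>1$

Let $-m<\xi<1$ and $\xi\ne-1$. Put $V=qz^{-\alpha}$, and scale so that $V(1)=1$. Then $T\propto\int z^{-1}(q-hz^\alpha)^{-1/2}dz$ with $h=e^x<1$. Put $W=dT/dx$. The roots $z_\pm$ of $q$ satisfy

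$$z_s<z_-<0<z_+<1\quad(\xi>-1),\qquad 0<z_-<z_s<z_+<1\quad(\xi<-1).$$

Continue $V$ and $\sqrt q$ from $(z_+,\infty)$ to the upper half-plane. For small $s>0$, let $A_1$, $A_2$, $I$ be the integrals of $V^{-s}dz/(z\sqrt q)$ over $(z_+,1)$, over $(1,\infty)$, and along the curve $\arg V=0$ from $1$ to $0$. Integrating first in $h$ shows that $-(T\mathbf 1_{x<0})'$ has transform

$$\propto\Gamma(1-s)\Gamma(\tfrac12+s)(A_1+A_2)\cos\pi s.$$

Put

$$\hat\chi_1=\operatorname{Re}\big[e^{-i\pi s}(I-A_2)\big],\qquad \hat\chi_2=\operatorname{Re}\big[e^{i\pi s}(A_1+I)\big].$$

Then $\hat\chi_2-\hat\chi_1=(A_1+A_2)\cos\pi s-2\sin\pi s\operatorname{Im}I$. The last term contributes a multiple of $\Gamma(\frac12+s)\operatorname{Im}I/\Gamma(s)$, which is supported in $x\ge0$. So on $x<0$, the function $-W$ is a positive multiple of the inverse transform of

$$\Gamma(1-s)\Gamma(\tfrac12+s)(\hat\chi_2-\hat\chi_1). \tag{17}$$

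The Gamma factor corresponds to the totally positive kernel $e^x(1+e^x)^{-3/2}$.

### 6.1. The two densities

Put $\Psi=\sqrt q/(2p)$ and $x=\log|V|$. For $m>2$, $\chi_1$ is $\operatorname{Re}\Psi$ on the curve $\Gamma_1:\arg V=-\pi$, from $\infty$ to $0$. If $\xi>-1$, then $\chi_2=0$.

Let $\xi<-1$. Let $N$, $J_1$, $J_2$ be the integrals of $|V^{-s}dz/(z\sqrt q)|$ over $(-\infty,0)$, $(0,z_-)$, $(z_-,z_+)$. Cauchy's theorem gives

$$I-A_2=e^{i\pi\varepsilon s}N,\qquad A_1+I=ie^{-i\pi s}J_2+e^{-2i\pi s}J_1.$$

Equating imaginary parts, we find

$$\hat\chi_1=N\cos\pi(1-\varepsilon)s,\qquad \hat\chi_2=\frac{J_2\cos\pi s-N\sin\pi\varepsilon s}{2\sin\pi s}. \tag{18}$$

So for $3/2<m<2$, $\chi_1$ is again $\operatorname{Re}\Psi$, now on $\Gamma_1:\arg V=(1-2\varepsilon)\pi$. The function $\chi_2$ is $\operatorname{Re}\Psi$ on the curve $\arg V=\pi$ from $z_s$ to $0$. It is supported in $x\ge\ell:=\log|V(z_s)|$.

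Let $\vartheta,\theta_1,\theta_s,\theta_\pm$ be the arguments of $z$, $z-1$, $z-z_s$, $z-z_\pm$. Then

$$\Theta:=\arg(-1/\Psi)=\theta_1+\theta_s-\tfrac12(\theta_++\theta_-)\in(0,\tfrac{3\pi}2).$$

So $\operatorname{Re}\Psi$ has the sign of $\Theta-\pi/2$. If $\xi<-1$, then $\Theta>\frac12(\theta_++\theta_-)>\vartheta$. In particular $\chi_2\ge0$, because $\theta_++\theta_-=\pi+\alpha\vartheta$ on its curve.

**Lemma 8.** *If $m>2$, $m\ne3$ and $\xi\ne0$, then $\chi_1$ has at most two sign changes. If $\xi<-1$, $m>3/2$ and $m\ne2$, it has pattern $(-,+)$.*

*Proof.* With $v$ as in §3.1, we have $d\log\Psi/dx=\frac12+qv/(2p^2)$ on $\Gamma_1$. Where $\Theta=\pi/2$ we have $q/p^2<0$, so $d\Theta/dx$ has the sign of $2v_2\operatorname{Re}z+v_1$.

If $\xi<-1$ and $m\le3$, such points have $\operatorname{Re}z>0$, and $v_2\ge0$, $v_1>0$. The pattern follows.

Now let $m>2$. It suffices to show that $\Gamma_1$ meets the line $\operatorname{Re}z=a:=-v_1/(2v_2)$ at most once, and transversally. On this line,

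$$2\operatorname{Im}z\;\frac{\partial\arg V}{\partial\operatorname{Im}z}=\sin2\theta_++\sin2\theta_--\alpha\sin2\vartheta.$$

So it is enough to prove, at each intersection, that

$$(\sin2\theta_++\sin2\theta_-)/\sin2\vartheta<\alpha. \tag{19}$$

At an intersection, $\theta_++\theta_-=\alpha\vartheta-\pi$. There are three cases.

- If $\vartheta\le\pi/4$, then $\alpha\sin2\vartheta\ge4\alpha\vartheta/\pi>4$.
- If $\vartheta'=\pi-\vartheta\le\pi/4$, the angles $\pi-\theta_\pm$ have sum less than $\alpha\vartheta'$. Bound $\sin2\theta$ by its tangent at $\vartheta'$, and use $2\vartheta'<\tan2\vartheta'$.
- Otherwise $Y=\tan^2\vartheta\ge1$. The left side of (19) is $f(\delta_+)+f(\delta_-)$, where $f(\delta)=\delta(1+Y)/(\delta^2+Y)$ and $\delta_\pm=1-z_\pm/a$. One computes $\delta_++\delta_-=6/m$. For $\delta\ge0$ we have $f(\delta)\le\delta+2(1-\delta)/(1+Y)$. If one $\delta_\pm$ is negative, the other is larger in modulus and exceeds $1$, as $m<6$; the sum is then at most $6/m$. In all cases the sum is at most $\max(2,6/m)<\alpha$.

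Finally, let $\xi<-1$ and $m>3$. Then $\Theta$ runs from $\pi/\varepsilon<\pi/2$ to $\pi$. So the number of sign changes is odd, hence one. ∎

By (17) and (Z2), $W$ is tame for $|\xi|<1$, $2<m<6$, $m\ne3$, $\xi\ne0$.

From now on $\xi<-1$. After rescaling, Lemma 4 applies to $N$ with some $\eta>1$:

$$\frac{\Gamma(\frac12+s)}{\Gamma(s)}N\doteq\frac{\Gamma(1+ms)\Gamma(1-\varepsilon s)}{\Gamma(1+s)}\hat\Phi,\qquad \Phi\ge0. \tag{20}$$

### 6.2. The case $3/2<m<6$, $m\ne2$

Put $\chi=\chi_2-\chi_1$ and $\hat g=\hat\chi\,\Gamma(\frac12+s)/\Gamma(1+s)$. We claim that $g\ge0$ on $x>\ell$.

By (18),

$$s\hat g=\frac{\Gamma(1-s)}{2\Gamma(\frac12-s)}J_2-\Omega\,\frac{\Gamma(\frac12+s)}{\Gamma(s)}N,\qquad \Omega=\cos\pi(1-\varepsilon)s+\frac{\sin\pi\varepsilon s}{2\sin\pi s}.$$

The first term is supported in $x\le\ell$. Also $g(+\infty)=0$, since $\chi_1$ and $\chi_2$ both tend to $\Psi(0)$. Integrate from $+\infty$ and use (20). It then suffices to show that

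$$\Omega(s)\,\frac{\Gamma(1+ms)\Gamma(-\varepsilon s)}{\Gamma(1+s)} \tag{21}$$

is positive on a strip just left of $0$.

If $\varepsilon>1$, then $2\Omega\sin\pi s=2\sin\pi\varepsilon s-\sin\pi(\varepsilon-2)s$. By Rouché's theorem, its nonzero zeros are real numbers $\pm b_k$ with $|\varepsilon b_k-k|\le1/6$. So (21) is proportional to

$$\Gamma(1+ms)\Gamma(-\varepsilon s)\Gamma(1-s)\prod_k(1-s^2/b_k^2).$$

We have $b_k\ge(k-1)/\varepsilon$, and $b_k\ge k/m$ because $m\le6$. So (P1) applies.

If $1/2<\varepsilon<1$, then (21) is a positive combination of

$$\frac{\Gamma(1+ms)\Gamma(-s)}{\Gamma(1+\varepsilon s)}\quad\text{and}\quad\frac{\Gamma(1+ms)}{\Gamma(1+s)\Gamma(\frac12+(1-\varepsilon)s)}\cdot\frac{\Gamma(-\varepsilon s)}{\Gamma(\frac12-(1-\varepsilon)s)}.$$

The first and third fractions are positive by (P1). The middle one reduces by (P1) to the case $m=3/2$. There it is $\doteq\Gamma(1+\frac32s)\Gamma(1+\frac12s)/\Gamma(1+s)^2$, which is positive by (P2). This proves the claim.

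Now write $\chi$ and $g$ as functions of $u=e^x$. Then (17) becomes

$$-T'(h)\propto\int_0^\infty\frac{g(u)\,du}{(h+u)^2},\qquad g(u)\propto\int_0^u\frac{\chi(u')\,du'}{\sqrt{u'(u-u')}}.$$

Put $L=e^\ell$ and $y=1/(L+h)$, and split the first integral at $L$. This shows that $-(L+h)^2T'$ is proportional to

$$Z(y)=\int_0^L\mathsf c(ay)\,d\nu(a)+\int_L^\infty\frac{g(u)\,du}{(1+(u-L)y)^2},\qquad \mathsf c(w)=\int_0^1\frac{dt}{\sqrt{1-t}\,(1-tw)^2}.$$

Here $d\nu(a)$ has the sign of $-\chi_1(L-a)$. By Lemma 8, it is negative for $a<a_1$ and positive for $a>a_1$, for some $a_1\in[0,L]$.

The function $\mathsf c'$ has positive Taylor coefficients, so $\log\mathsf c'(e^w)$ is convex. Hence $\mathsf c'(ay)/\mathsf c'(a_1y)$ increases in $y$ for $a>a_1$, and decreases for $a<a_1$. The derivative of the second integral is nonpositive and increasing. Therefore $Z'(y)/\mathsf c'(a_1y)$ is increasing, and $T'$ is tame with gauge $(L+h)^{-2}$.

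### 6.3. The case $5/4<m\le3/2$

By (Z1), it suffices to prove that $(1-\partial)(1-\varepsilon\partial)(-W)\ge0$ on $x<0$.

This operator maps $e^x(1+e^x)^{-3/2}$ to a positive function, because $\varepsilon\le1/2$. So the term with $\chi_2$ in (17) contributes positively.

For the other term, put $\hat T_-=\Gamma(\frac12+s)\operatorname{Im}I/\Gamma(1+s)$. The function $T_-$ is supported in $x\ge0$. Since $\operatorname{Im}I=N\sin\pi\varepsilon s$, (20) gives $\hat T_-\doteq\hat B_{1/m}(ms)\hat\Phi$, so $T_-\ge0$. The contribution of $\hat\chi_1$ is $\pi\Lambda*T_-$, where

$$\hat\Lambda=-\frac{s(1-s)(1-\varepsilon s)\cos\pi(1-\varepsilon)s}{\sin\pi s\,\sin\pi\varepsilon s},\qquad 0<\operatorname{Re}s<1.$$

It remains to show that $\Lambda\ge0$ on $x\le0$.

Up to a positive constant, $\Lambda$ is the convolution of $e^{2x/\varepsilon}(1+e^{x/\varepsilon})^{-3}$ with $-\operatorname{Re}(\zeta/(1-\zeta))^2$, where $\zeta=e^{x+i\pi\varepsilon}$. The argument of $\zeta/(1-\zeta)$ increases from $\pi\varepsilon>\pi/4$ to $\pi$. So the second function has pattern $(+,-)$. By (Z2), we only need $\Lambda(0)\ge0$.

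Inversion on the imaginary axis, with half a residue at $0$, gives

$$2\pi\varepsilon\Lambda(0)=\varepsilon(1+\varepsilon)\int_{\mathbb R}t^2(\coth\pi t\,\coth\pi\varepsilon t-1)\,dt-\frac1\pi.$$

This vanishes at $\varepsilon=1/2$, since $\int_{\mathbb R}u^2/\sinh^2u\,du=\pi^2/3$. With $\lambda=1/\varepsilon\ge2$, the first term equals

$$(1+\lambda)\int_{\mathbb R}t^2\lambda(\coth\pi\lambda t\,\coth\pi t-1)\,dt.$$

Its integrand increases with $\lambda\ge2$, because $(u\coth u)'\ge\tanh(u/2)$ for $u>0$. So $\Lambda(0)\ge0$, and $W$ is tame with gauge $e^x$.

## 7. Boundary lines and conclusion

Tameness passes to limits of parameters when the gauges have locally uniformly bounded logarithmic derivatives with respect to $E$. Indeed, compact families of periodic orbits persist, and $dT/dE$ converges locally uniformly. Along a subsequence, the normalized gauges and the turning points converge too. A nowhere vanishing function is tame with its modulus as gauge.

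We apply this to the lines not yet covered. Note that $|dx/dE|=1/|E-q(1)|$.

- **$m=0$, $0<\xi<1$; and $m=1$, $|\xi|<1$.** Approach from $0<m<1$, using §4.1 and §4.2. The gauges have logarithmic $x$-derivative $O(1/(m(1-m)))$, while $|dx/dE|=O(m(1-m))$.
- **$\xi=-1$, $1\le m<3/2$.** Approach from §5.3. The corresponding bounds are $O(1/\varepsilon)$ and $O(\varepsilon)$.
- **$\xi=-1$, $3/2\le m<6$; and the lines $m=2$, $m=3$, $\xi=0$ omitted in Section 6.** Approach from Section 6. The gauges there are translates of $e^x(1+e^x)^{-3/2}$ or $e^x(1+e^x)^{-2}$, or positive mixtures of them. Their logarithmic derivatives are bounded.

Every parameter is now covered. In each case $dT/dE$ vanishes identically or has at most two zeros, which proves the Theorem. The Corollary follows from [3, 4, 6, 7, 14], and the bound is attained by [2]. ∎
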